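\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Pk}{\mathrm{Pk}}
\newcommand{\bc}{\mathrm{bc}}
\newcommand{\As}{\mathrm{As}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Orb}{\mathrm{Orb}}
\newcommand{\SOrb}{\mathrm{SOrb}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\pair}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
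\numberwithin{equation}{section}

\title{Base change doubling and global Galois periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E/F$ be a quadratic extension of number fields which is split at infinity. We prove a formula of Ichino--Ikeda type for the $\Sp_{2n}(\BA_F)$-period of a cuspidal representation of $\Sp_{2n}(\BA_E)$ whose transfer to $\GL_{2n+1}$ is cuspidal. We assume a regularity condition at one place, which may be unramified, and we do not assume genericity. It follows that the period is an Euler product, although local multiplicity one fails, and that its non-vanishing obeys a local-global principle.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}
Prasad \cite{pra} conjectured that the Galois periods of a representation of a $p$-adic group are indexed by the descents of its $L$-parameter. The multiplicities have been studied by the theta correspondence in \cite{lu,cz} and by local trace formulae in \cite{bp,bw}. C.~Zhang \cite{cz} also points to the global periods as the next object of study. For these, the conjectures of Sakellaridis and Venkatesh \cite[Sect.~17]{sv} suggest an exact formula in terms of adjoint $L$-values.

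The global theory began with the work of Harder, Langlands and Rapoport \cite{hlr} on Hilbert modular surfaces. Exact formulae are known for $\GL_N(E)$ with respect to $\GL_N(F)$ \cite{fli88} and to unitary groups \cite{jac05,flo}, and for $\mathrm{SL}_2$ \cite{ap}. All of them pass through Whittaker models. This paper proves such a formula for symplectic groups of any rank and for every member of a stable packet, including those without a Whittaker model.

\subsection{Main results}
Let $E/F$ be a quadratic extension of number fields in which every archimedean place splits. Let $\eta$ be its quadratic character and $\BA$ the ring of adeles of $F$. Let $W_F$ be a symplectic space of dimension $2n$ over $F$, and set
$$H=\Sp(W_F),\quad G=\R_{E/F}H,\quad N=2n+1,\quad H'=\PGL_N,\quad G'=\R_{E/F}H'.$$
The \emph{Galois period} of a cusp form $\varphi$ on $G(\BA)$ is
$$\CP(\varphi)=\int_{H(F)\backslash H(\BA)}\varphi(h)\,dh.$$

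Let $\Pi$ be a self-dual cuspidal representation of $G'(\BA)$. For each place $v$ of $F$, Arthur \cite{art} attaches to $\Pi_v$ a finite packet $\Pk(\Pi_v)$ of irreducible representations of $G(F_v)$. Let $\Pk(\Pi)$ be the set of products $\otimes_v\pi_v$ with $\pi_v\in\Pk(\Pi_v)$ spherical for almost all $v$. By \cite[Theorem 1.5.2]{art}, these are exactly the discrete automorphic representations that transfer to $\Pi$, and each has multiplicity one. They are cuspidal because $\Pi$ is.

We say that $\Pi$ is \emph{regular at} a finite place $v_0$ of $F$ if one of the following holds.
\begin{enumerate}
\item[(R1)] $v_0$ is odd and inert in $E$, $\Pi_{v_0}$ is unramified, and its $N$ Satake eigenvalues are distinct.
\item[(R2)] $v_0$ splits in $E$ and the members of $\Pk(\Pi_{v_0})$ are square-integrable.
\end{enumerate}
In this subsection we assume that $\Pi$ is regular at some place. We say that $\Pi$ \emph{descends} if it is the base change $\bc(\sigma)$ of a self-dual cuspidal representation $\sigma$ of $H'(\BA)$. Since $N$ is odd, such a $\sigma$ is unique.

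Our main result is the period formula.

\begin{thm}[Theorem \ref{thm main}]\label{intro main}
If $\Pi$ does not descend, then $\CP$ vanishes on every member of $\Pk(\Pi)$. Suppose that $\Pi$ descends to $\sigma$, and let $\pi\in\Pk(\Pi)$. There are local periods $\alpha_{\pi_v}\in\Hom_{H(F_v)}(\pi_v,\BC)$, depending only on $\sigma_v$ and $\pi_v$, such that for $0\neq\varphi=\otimes_v\varphi_v\in\pi$ and every large finite set $S$ of places,
$$\frac{|\CP(\varphi)|^2}{\pair{\varphi,\varphi}}
=\prod_{i=1}^n\frac{L^S(2i,\eta)}{\zeta_F^S(2i)}\cdot
\frac{L^S(1,\sigma,\wedge^2\otimes\eta)}{L^S(1,\sigma,\wedge^2)}\cdot
\prod_{v\in S}\frac{|\alpha_{\pi_v}(\varphi_v)|^2}{\pair{\varphi_v,\varphi_v}}.$$
The left side is formed with Tamagawa measures.
\end{thm}

Here $\wedge^2$ is the adjoint representation of the dual group $\SO_N(\BC)$ of $H$. The theorem implies that $\CP$ is a pure tensor. This has no formal explanation, since the spaces $\Hom_{H(F_v)}(\pi_v,\BC)$ are in general not one-dimensional, even at unramified inert places.

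Our second result characterizes the local periods. Let $X=H\backslash G$, and let $X'$ be the space of non-degenerate Hermitian matrices of size $N$ modulo scalars. In Sect.~\ref{sec transfer} we construct a transfer of test functions between $X(F_v)$ and $X'(F_v)$. In Sect.~\ref{subsec gl} we attach to $\sigma_v$ a distribution $I_{\sigma_v}$ on $X'(F_v)$. Write $\Theta_{\pi_v,\alpha,\beta}$ for the relative character of two local periods $\alpha,\beta$.

\begin{thm}[Theorem \ref{thm local}]\label{intro local}
Suppose that $\Pi$ descends to $\sigma$. For each $v$ there is a constant $\zeta_v$ of modulus one such that
$$I_{\sigma_v}(f')=\zeta_v\sum_{\pi_v\in\Pk(\Pi_v)}\Theta_{\pi_v,\alpha_{\pi_v},\alpha_{\pi_v}}(f)$$
whenever $f$ and $f'$ match. This determines each $\alpha_{\pi_v}$ up to a scalar of modulus one, and at least one of them is non-zero. If $v$ splits and $\pi_v=\rho_1\otimes\rho_2$, then $\alpha_{\pi_v}$ is the canonical pairing when $\rho_1\cong\rho_2^\vee$, and is zero otherwise.
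\end{thm}

Our last result is the criterion for non-vanishing.

\begin{cor}[Corollary \ref{cor nonzero}]\label{intro nonzero}
The period $\CP$ is non-zero on $\pi\in\Pk(\Pi)$ if and only if the Asai $L$-function $L^S(s,\Pi,\As)$ has a pole at $s=1$ and $\alpha_{\pi_v}\neq0$ for all $v$. If the pole exists, then $\CP$ is non-zero on some member of $\Pk(\Pi)$.
\end{cor}

For instance, take $F=\mathbb{Q}$ and $E$ real quadratic. The archimedean component may be the product of a holomorphic discrete series and its dual. Thus the results apply to Hilbert--Siegel modular forms, which are not generic when $n\geq2$.

\subsection{The method}
We compare the relative trace formulae of $X/H$ and $X'/H'$. Twisted comparisons of this kind were proposed by Getz and Wambach \cite{gw}, and a theory of endoscopy for symmetric varieties has been developed by Leslie \cite{les}. A local comparison with a twisted Galois pair of $\GL_N$ appears in \cite{bw}. Two observations make our comparison possible.

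\subsubsection{}
The base change doubling of \cite{cz} realizes $X$ as an open subset of a Lagrangian Grassmannian. After the twist introduced there, this Grassmannian and its $H$-action do not depend on $E$. For $E=F\times F$ the open subset is $H$ itself. Hence $X$ is covered by open sets which are $H$-equivariantly isomorphic to open sets of $H$. The same holds for $X'$ and twisted $\PGL_N$. Smooth transfer and the fundamental lemma for Galois symmetric spaces then follow from the known results for groups. In coordinates the isomorphisms are composites of two Cayley transforms, and we work with these formulae directly.

\subsubsection{}
A simple trace formula usually requires a square-integrable local component. For Galois periods an inert unramified place does the same work: under (R1), a relative character is determined by its restriction to the elliptic set. So only elliptic terms have to be stabilized. The endoscopic terms and the continuous spectrum are then removed by the multipliers of Beuzart-Plessis, Liu, Zhang and Zhu \cite{blzz}.

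\subsection{Some remarks}

\subsubsection{}
Condition (R1) imposes no ramification. Suppose that $F$ is totally real and that $\sigma$ is self-dual and regular algebraic. The identity component of its $\ell$-adic monodromy group contains elements whose squares have distinct eigenvalues, because the Hodge--Tate weights are distinct. By Chebotarev's theorem, (R1) holds for $\bc(\sigma)$ unless $E$ lies in the finite extension cut out by the component group. This excludes only finitely many $E$.

\subsubsection{}
We do not treat non-cuspidal $\Pi$, or real places that become complex. At the finitely many ramified non-split places, $\alpha_{\pi_v}$ is defined by a character identity, as are the unitary periods of \cite{flo}. We do not identify it there with the Plancherel density of \cite{sv}. When the packet at such a place has several members, we do not determine which $\alpha_{\pi_v}$ vanish.

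\subsubsection{}
We use Arthur's classification \cite{art} for quasi-split symplectic and orthogonal groups throughout.

\subsection{Structure of this paper}
Section \ref{sec doubling} relates the spaces attached to different quadratic algebras and describes their orbits. Section \ref{sec transfer} proves smooth transfer and the fundamental lemma. Section \ref{sec char} studies local relative characters. Section \ref{sec rtf} compares the trace formulae. Section \ref{sec periods} proves the main results.

\subsection{Notation and convention}
We write $E=F(\tau)$ with $\tau^2=\kappa\in F^\times$, and $z\mapsto\bar z$ for the conjugation. We fix a non-trivial additive character $\psi$ of $\BA/F$, or of $F$ when $F$ is local. The groups $H(F_v)$ and $G(F_v)$ carry the local Tamagawa measures attached to a Chevalley gauge form and to $\psi$ and $\psi\circ\tr_{E/F}$. The space $X(F_v)$ carries the quotient measure. We put $[L]=L(F)\backslash L(\BA)$.

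Archimedean test functions are finite under a maximal compact subgroup of the group over $E$. A $p$-adic field is \emph{good} if $p$ is large in terms of $n$ and the absolute ramification index. The \emph{basic function} of a space is the characteristic function of its integral points.

\section{Base change doubling}\label{sec doubling}

In this section $F$ is any field of characteristic $0$.

\subsection{The spaces}
For $\kappa\in F^\times$ let $E_\kappa=F\oplus F\tau$ with $\tau^2=\kappa$. Let $L$ be a symplectic group, an even special orthogonal group, or a product of the two, with standard representation of dimension $2n$. Set
$$X_\kappa^L=\{x\in L(E_\kappa)\mid x\bar x=1\}.$$
The group $L(E_\kappa)$ acts by $x\cdot g=\bar g^{-1}xg$, so $L(F)$ acts by conjugation. We omit $L$ when $L=H$. Since $\mathrm{H}^1(F,H)$ is trivial, $X_\kappa(F)=H(F)\backslash H(E_\kappa)$.

Write $x=s+\tau u$ with $s,u$ defined over $F$. Apart from the determinant, the conditions on $x$ say that $s$ is self-adjoint, $u$ is skew-adjoint, and
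\begin{equation}\label{equ su}su=us,\qquad s^2-\kappa u^2=1.\end{equation}
The characteristic polynomial of $s=(x+x^{-1})/2$ is the square of a monic polynomial $p_x(t)=\prod_{i=1}^n(t-s_i)$ over $F$.

Let $X'_\kappa$ be the space of invertible Hermitian matrices $y=b+\tau\omega$ of size $N$ modulo $\mathbb{G}_m$. Here $b$ is symmetric and $\omega$ is alternating. The group $H'(E_\kappa)$ acts by $y\cdot g={}^t\bar g\,y\,g$. The eigenvalues of $\bar y^{-1}y$ have the form $1,\lambda_1^{\pm1},\dots,\lambda_n^{\pm1}$. We put $s_i=(\lambda_i+\lambda_i^{-1})/2$ and $p_y(t)=\prod_i(t-s_i)$.

Where $p(-1)\neq0$, define the \emph{Cayley parameter} by $\xi=u(1+s)^{-1}$ for $x$, and by $\xi=b^{-1}\omega$ for $y$. Then $x$, respectively $\bar y^{-1}y$, equals $(1+\tau\xi)(1-\tau\xi)^{-1}$.

If $\kappa=c^2$, the substitution $\tau\mapsto c$ identifies $X^L_\kappa$ with $L$. It identifies $X'_\kappa$ with the non-degenerate bilinear forms modulo scalars, that is, with twisted $\PGL_N$.

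\subsection{Changing the quadratic algebra}
Let $\kappa,\kappa'\in F^\times$, with generators $\tau,\tau'$, and put $r=\kappa'/\kappa$. Define
$$D(t)=(1+r)+(1-r)t,\qquad m(t)=\frac{(1-r)+(1+r)t}{D(t)},\qquad \delta(p)=\prod_{i=1}^n\frac{D(s_i)}2.$$

\begin{prop}\label{prop mobius}
The formulae
$$s+\tau u\longmapsto m(s)+2\tau'uD(s)^{-1},\qquad b+\tau\omega\longmapsto b+\tau'\omega$$
define isomorphisms from the open subsets $\delta(p)\neq0$ of $X^L_\kappa$ and $X'_\kappa$ onto the analogous open subsets of $X^L_{\kappa'}$ and $X'_{\kappa'}$. They commute with $L$ and $H'$ respectively, replace each $s_i$ by $m(s_i)$, and preserve $\xi$. The same holds over a local ring in which $2,\kappa,\kappa'$ are units.
\end{prop}

\begin{proof}
A direct computation gives
\begin{equation}\label{equ m}
m(t)^2-1=\frac{4r(t^2-1)}{D(t)^2},\quad 1+m(t)=\frac{2(1+t)}{D(t)},\quad m(t)-m(t')=\frac{4r(t-t')}{D(t)D(t')}.
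\end{equation}
The first identity shows that \eqref{equ su} is preserved. The second sh ows that $\xi$ is preserved, and so is the multiplicity of the eigenvalue $-1$, hence the determinant. Exchanging $\kappa$ and $\kappa'$ gives the inverse map.

For $y$, let $0,\pm\xi_i$ be the eigenvalues of $\xi$. Then $s_i=(1+\kappa\xi_i^2)/(1-\kappa\xi_i^2)$, so $D(s_i)/2=(1-\kappa'\xi_i^2)/(1-\kappa\xi_i^2)$. Therefore $\det(b+\tau'\omega)=\delta(p_y)\det(b+\tau\omega)$, and the new roots are the $m(s_i)$. These identities hold on a dense open set, and thus everywhere.
\end{proof}

\subsection{Regular orbits}
From now on we drop $\kappa$ from the notation when it is fixed. Call $p$ \emph{regular} if its roots are distinct and different from $\pm1$. For such $p$ define \'etale algebras
$$K^+=F[t]/(p),\qquad K=K^+[\xi]\Big/\Big(\xi^2-\frac{t-1}{\kappa(t+1)}\Big).$$
Let $w\mapsto w^*$ be the involution of $K/K^+$ and $T_p$ its norm one torus. Let $\chi$ be the characteristic polynomial of $\xi$ over $F$, and put $A_p=K^{+\times}/\mathrm{N}_{K/K^+}K^\times$. We call $p$ \emph{elliptic} if it is regular and $T_p$ is anisotropic. This means that $K/K^+$ is a product of quadratic field extensions.

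\begin{lem}\label{lem orbits}
Let $p$ be regular. The $H(F)$-orbits in $X(F)$ with invariant $p$, and the $H'(F)$-orbits in $X'(F)$ with invariant $p$, are both parametrized by $A_p$. All stabilizers are isomorphic to $T_p$.
\end{lem}

\begin{proof}
The orbits in $X(F)$ correspond to symplectic spaces with a skew-adjoint operator of characteristic polynomial $\chi$. Such a space is isomorphic to $K$ with the form $\tr_{K/F}(aw_1w_2^*/\chi'(\xi))$, for a unique $a\in A_p$. Its automorphism group is $T_p$.

For $y\in X'(F)$, the space $F^N$ is the orthogonal sum of the line $\ker\xi$ and the image of $\xi$. Scale $y$ so that $b$ represents $1$ on the line. On the image, $\omega$ is symplectic, $\xi$ is skew-adjoint and $b=\omega\xi^{-1}$. This again gives a class in $A_p$, and the construction can be reversed. An element of the stabilizer has a unique lift to $\GL_N$ acting trivially on the line, and this lift lies in $T_p$.
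\end{proof}

We write $x_a$ and $y_a$ for representatives. Proposition \ref{prop mobius} preserves $K$, $\xi$ and $a$.

\section{Smooth transfer}\label{sec transfer}

In this section $F$ is a local field of characteristic $0$. If it is archimedean, we assume that $\kappa$ is a square.

\subsection{Matching functions}
For a test function $f$ and a point $x$ with regular invariant $p$, let $\Orb(x,f)$ be the integral of $f$ over the orbit of $x$. We use the same measure on $T_p(F)$ for all spaces. Let $\SOrb(x,f)$ be the sum of these integrals over the rational orbits in the geometric orbit of $x$.

An \emph{endoscopic datum} is a triple $\fe=(n_1,n_2,d)$ with $n_1+n_2=n$, $n_2\geq1$ and $d\in F^\times/F^{\times2}$. Put $H_\fe=\Sp_{2n_1}\times\SO_{2n_2}$, where the second factor is quasi-split of discriminant $d$, and put $X_\fe=X^{H_\fe}$. Let $\eta_d$ be the quadratic character attached to $d$.

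A point $x_\fe\in X_\fe(F)$ gives a factorization $p=p_1p_2$. If $p$ is regular, then $K=K_1\times K_2$ accordingly. The quadratic character $\eta_2$ of $K_2/K_2^+$ restricts to $\eta_d$ on $F^\times$. Define
\begin{equation}\label{equ Delta}
\Delta(x_\fe,a)=\eta_2(a)\,\eta_d(p(-1))^{\epsilon}\,|\mathrm{Res}(p_1,p_2)|\,|p_2(1)p_2(-1)|^{1/2},\qquad a\in A_p,
\end{equation}
where $\mathrm{Res}$ is the resultant. The exponent $\epsilon\in\{0,1\}$ is fixed in the next subsection. It does not depend on $F$, and its value plays no role.

\begin{defn}
Let $f,f',f^\fe$ be test functions on $X(F)$, $X'(F)$, $X_\fe(F)$. We say that $f'$ \emph{matches} $f$ if
$$\sum_{a\in A_p}\Orb(y_a,f')=\sum_{a\in A_p}\Orb(x_a,f)$$
for all regular $p$. We say that $f^\fe$ \emph{matches} $f$ if
$$\SOrb(x_\fe,f^\fe)=\sum_{a\in A_p}\Delta(x_\fe,a)\Orb(x_a,f)$$
for all $x_\fe$ with regular invariant $p$.
\end{defn}

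\subsection{The split case}
Let $\kappa=c^2$. Then the first relation is the twisted endoscopic transfer from $\GL_N$ to $\Sp_{2n}$, after integration over the center. Indeed, the transfer factor for this datum is trivial \cite{wal10}, and the two Weyl discriminants agree up to a power of $2$. Our normalization differs from the standard one by a power of $|2|$ whose exponent depends only on $n$.

The second relation is the ordinary endoscopic transfer, up to a constant. To see this, let $P$ be the characteristic polynomial of $x=(1+c\xi)(1-c\xi)^{-1}\in K$. By \cite[Sect.~1.10]{wal10}, the transfer factor is a constant multiple of the product of three terms: the ratio of Weyl discriminants, a power of $\eta_d(P(-1))$, and $\eta_2(a\chi'(\xi)^{-1}P'(x)x^{1-n})$. We have
$$P'(x)x^{1-n}=\tfrac12c^{2n-1}\chi'(\xi)(1-c^2\xi^2)^{1-n}P(-1),\qquad P(-1)=(-2)^np(-1),$$
and $1-c^2\xi^2$ is a norm from $K$. So the transfer factor is a constant multiple of \eqref{equ Delta} for one value of $\epsilon$, which we now fix.

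We shall use the following known results for $\kappa=c^2$.
\begin{enumerate}
\item[(T1)] Every $f'$ matches some $f$, and every $f$ is matched by some $f'$ and some $f^\fe$. See \cite{wal08,ngo,mw} and \cite[Corollary 2.1.2]{art}.
\item[(T2)] Let $F$ be good, $c$ a unit and $\eta_d$ unramified, and give the groups of integral points volume one. Then the homomorphisms of spherical Hecke algebras given by the $L$-embeddings produce matching functions. See \cite{ngo,wal08,hal,lmw}.
\item[(T3)] For archimedean $F$, matching is preserved by Paley--Wiener multipliers that correspond under the $L$-embeddings. This holds because the dual transfer of characters respects infinitesimal characters; see \cite[Chap.~IV]{mw}.
\end{enumerate}
No constant intervenes in (T2). One sees this by evaluating the basic functions at an integral $p$ with regular reduction: on each side one orbit contributes, and $\Delta=1$ on it.

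\subsection{The general case}

\begin{thm}\label{thm transfer}
Let $F$ be non-archimedean and $\kappa$ arbitrary.
\begin{enumerate}
\item Every $f'$ matches some $f$, and every $f$ is matched by some $f'$ and some $f^\fe$.
\item Let $F$ be good, $\kappa$ a unit and $\eta_d$ unramified, with measures as in \textup{(T2)}. Then the basic functions match.
\end{enumerate}
\end{thm}

\begin{proof}
We may assume that $\kappa$ is not a square. For $c\in F^\times$ apply Proposition \ref{prop mobius} with $\kappa'=c^2$, and write $\delta_c$ for $\delta$. We have $\delta_c(p)=0$ exactly when $(r+1)/(r-1)$ is a root of $p$. For a given $p$ this happens for at most $n$ values of $c^2$.

Let $p'=p_1'p_2'$ be the new invariant. By \eqref{equ m}, each of the ratios
$$\frac{p'(-1)}{p(-1)},\qquad\frac{\mathrm{Res}(p_1',p_2')}{\mathrm{Res}(p_1,p_2)},\qquad\frac{p_2'(1)p_2'(-1)}{p_2(1)p_2(-1)}$$
is a monomial in $r$, $\delta_c(p_1)$ and $\delta_c(p_2)$. Hence the factors \eqref{equ Delta} for $\kappa$ and for $c^2$ differ by a function $\nu(p_1,p_2)$ that is locally constant and non-zero on the whole set $\delta_c(p)\neq0$, including its non-regular points.

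(1) Multiplying all test functions by a locally constant function of $p$ preserves matching. So we may assume that the given function is supported over a compact open set $\Omega$ of polynomials on which one $\delta_c$ does not vanish. Transport it to the space for $c^2$ and apply (T1). Multiply the result by the characteristic function of the image of $\Omega$, and transport it back. In the endoscopic case, also correct by $\nu$.

(2) If $p$ is not integral, all the orbital integrals vanish. If $p$ is integral, we can choose $c\in\CO_F^\times$ such that $\delta_c(p)$ is a unit, because the residue field is large. The isomorphisms of Proposition \ref{prop mobius} then identify the integral points with invariant $p$ and those with invariant $p'$, and $\nu=1$. Now apply (T2).
\end{proof}

Call a test function \emph{elliptic} if $p$ is elliptic on its support. Call it \emph{balanced} if $\Orb(x,\cdot)$ takes the same value on it for all rational $x$ in a given geometric orbit with regular invariant.

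\begin{lem}\label{lem balanced}
Let $F$ be non-archimedean.
\begin{enumerate}
\item If $f$ is elliptic, then $f'$ and $f^\fe$ can be chosen elliptic and balanced.
\item Let $F$ be good, $\kappa$ a unit and $\eta_d$ ramified. Let $f$ be the basic function, or a spherical function if $\kappa$ is a square. Then $f^\fe=0$ matches $f$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The elliptic locus is open, and its space of rational orbits is a finite covering of an open set of polynomials. The orbit map is a submersion. So the orbital integrals of elliptic functions are exactly the locally constant compactly supported functions on this orbit space. Divide the prescribed sum equally among the rational orbits in each geometric orbit.

(2) Take $e\in\CO_F^\times$ with $\eta_d(e)=-1$. Conjugation by a diagonal similitude with factor $e$ preserves $f$ and multiplies $a$ by $e^{\pm1}$. It therefore changes the sign of $\Delta$.
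\end{proof}

\section{Relative characters}\label{sec char}

We keep the assumptions of Sect.~\ref{sec transfer}.

\subsection{Definition}
Let $\pi$ be an irreducible representation of $G(F)$. A \emph{relative character} of $\pi$ is a distribution $\beta\circ A$, where $A:C_c^\infty(X(F))\to\pi$ is $G(F)$-equivariant and $\beta\in\Hom_{H(F)}(\pi,\BC)$. If $\pi$ is unitary, the relative characters are the distributions
$$\Theta_{\pi,\alpha,\beta}(f)=\sum_{\varphi}\Big(\int_{H(F)\backslash G(F)}f(1\cdot g)\overline{\alpha(\pi(g)\varphi)}\,dg\Big)\beta(\varphi),$$
with $\varphi$ running over an orthonormal basis; compare \cite{cz}.

The space $\Hom_{H(F)}(\pi,\BC)$ has finite dimension \cite{del}. Hence $C_c^\infty(X(F))$ surjects onto the sum of its $\pi$-isotypic quotients, for any finite set of $\pi$. It follows that a finite sum $\sum_\pi\sum_i\Theta_{\pi,\alpha_i,\beta_i}$ determines the sesquilinear form $\sum_i\bar\alpha_i\otimes\beta_i$ on each $\pi$. We refer to this as \emph{linear independence}.

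If $\kappa$ is a square, only the representations $\rho^\vee\otimes\rho$ have non-zero relative characters. When $\alpha$ is the canonical pairing, $\Theta_{\pi,\alpha,\alpha}$ is the character of $\rho$ or of its dual, according to the order of the two factors.

\subsection{The linear side}\label{subsec gl}
Let $U\subset H'$ be the upper unipotent group, with the standard character defined by $\psi$. Let $Q$ be the image of the mirabolic subgroup, and $w$ the antidiagonal permutation matrix. We say that $\phi\in C_c^\infty(H'(F))$ is a \emph{Kloosterman transfer} of $f'$ if
$$\int_{U(E)}f'(a\cdot u)\,\bar\psi(\tr_{E/F}u)\,du=\eta\Big(\prod_ia_i^{n+1-i}\Big)\iint_{U(F)^2}\phi({}^tu_1au_2)\,\bar\psi(u_1u_2)\,du_1du_2$$
for all diagonal $a$, with self-dual measures. By \cite{jac03}, every $f'$ has a Kloosterman transfer and every $\phi$ is one. In the split case one takes $\phi=f'$.

Let $\sigma$ be a self-dual generic unitary representation of $H'(F)$. Its Bessel distribution is
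$$B_\sigma(\phi)=\sum_WW(1)\int_{H'(F)}\phi(g)W^\vee(wg)\,dg.$$
Here $W$ and $W^\vee$ run over bases of the Whittaker models of $(\sigma,\psi)$ and $(\sigma^\vee,\bar\psi)$ that are dual for the pairing $\int_{U(F)\backslash Q(F)}WW^\vee$. By the Bessel identity of Feigon, Lapid and Offen \cite{flo}, there is a non-zero $G'(F)$-map $\CW_\sigma$ from $C_c^\infty(X'(F))$ to the Whittaker model of $\bc(\sigma)$ such that
$$\CW_\sigma(f')(1)=B_\sigma(\phi).$$
Put $\varepsilon_\tau=\mathrm{diag}(\tau^n,\dots,\tau^{-n})$ and define
\begin{equation}\label{equ I}
I_\sigma(f')=|2|^k|\kappa|^l\int_{U(F)\backslash Q(F)}\CW_\sigma(f')(\varepsilon_\tau q)\,dq,
\end{equation}
with exponents $k,l$ chosen below. The integral is Flicker's convergent non-zero linear form on $\bc(\sigma)$. Since $\CW_\sigma$ is onto, $I_\sigma\neq0$. A change of $\psi$, $\tau$ or the measures multiplies $I_\sigma$ by a non-zero constant.

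Suppose that $\kappa=c^2$. Then
$$\CW_\sigma(f')(g_1,g_2)=\sum_WW(g_1)\int f'(g)W^\vee(w\,{}^tg_2^{-1}g)\,dg.$$
Substitute $\varepsilon_c^{-1}q$ for $q$ in \eqref{equ I}; this contributes a fixed power of $|\kappa|$. The integral becomes the twisted character of $\sigma$, extended by means of its Whittaker model and the pinned involution $g\mapsto(w\varepsilon_{-1}){}^tg^{-1}(w\varepsilon_{-1})^{-1}$. We now apply \cite[Theorem 2.2.1]{art}, together with parabolic induction if $\sigma$ is not tempered. It shows that there are $k,l\in\mathbb{Q}$, depending only on $n$, such that for matching functions
\begin{equation}\label{equ split}
I_\sigma(f')=\pm\sum_{\rho\in\Pk(\sigma)}\tr\,\rho(f).
\end{equation}
Here $\Pk(\sigma)$ is the packet of $H(F)$; it is stable under the contragredient. We use these $k,l$ for all $F$ and $\kappa$.

\begin{defn}
We call $\sigma$ \emph{transferable} if there is a finite sum $\Theta_\sigma$ of relative characters of members of $\Pk(\bc(\sigma))$ such that $I_\sigma(f')=\Theta_\sigma(f)$ for all matching $f$ and $f'$.
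\end{defn}

By \eqref{equ split}, every $\sigma$ is transferable in the split case.

\subsection{Restriction to the elliptic set}
Let $\Pi$ be a local component of a self-dual cuspidal representation of $G'$, at a place satisfying (R1) or (R2).

In case (R1), the Satake eigenvalues $t_1^{\pm1},\dots,t_n^{\pm1},1$ satisfy $q_E^{-1/2}<|t_i|<q_E^{1/2}$ by \cite{js81}, where $q_E$ is the size of the residue field of $E$. They are distinct, so their stabilizer in the Weyl group is trivial. The corresponding unramified principal series $\pi$ of $G(F)$ is therefore irreducible, and $\Pk(\Pi)=\{\pi\}$.

\begin{prop}\label{prop elliptic}
Let $\Theta$ be a finite sum of relative characters of members of $\Pk(\Pi)$. If $\Theta$ vanishes on all elliptic functions, then $\Theta=0$.
\end{prop}

\begin{proof}
In case (R2), $\Theta$ is a linear combination of characters of discrete series of $H(F)$. These are linearly independent on the elliptic set by the orthogonality relations.

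Assume (R1). Let $z$ be the element of the Bernstein center of $G(F)$ which is the discriminant of $(t_1^{\pm1},\dots,t_n^{\pm1},1)$ on the unramified component and zero on all others. Then $z(\pi)\neq0$. We claim that for every $f$,
\begin{equation}\label{equ cuspidal}
\Orb(x,zf)=0\quad\textrm{if $p_x$ is regular and not elliptic.}
\end{equation}

Such an $x$ commutes with a non-trivial split torus of $H$. After conjugation it lies in $M(E)$, where $P=MV$ is a parabolic subgroup of $H$ with $M=\GL_j\times\Sp_{2n-2j}$ and $j\geq1$. The set $X(F)\cap xV(E)$ is a single $V(E)$-orbit. As $x$ is regular, $V(F)$ acts simply transitively on it. By the Iwasawa decomposition of $H(F)$, it suffices to show that $zf$ has integral zero over this set, for all $f$ and all regular $x\in X(F)\cap M(E)$.

That integral factors through the normalized Jacquet module of $C_c^\infty(X(F)\cap P(E))$. We have $X(F)\cap P(E)=P(F)\backslash P(E)$, and $\delta_{P(E)}^{1/2}$ restricts to $\delta_{P(F)}$. So this Jacquet module is $C_c^\infty(M(F)\backslash M(E))$. The element $z$ acts on it through its image $z_M$ in the Bernstein center of $M(E)$.

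By the Plancherel decomposition, this module embeds in a product of irreducible $M(F)$-distinguished representations $\pi_1\otimes\pi_2$. On those outside the unramified component, $z_M$ is zero. For the others, $\pi_1$ is conjugate self-dual \cite{fli91}, so the multiset $\{t_1,\dots,t_j\}$ is stable under inversion. Then $t_1^{-1}$ occurs twice among the $N$ eigenvalues, and $z_M$ is again zero. This proves \eqref{equ cuspidal}.

By Hakim \cite{hak}, a relative character of a Galois pair is represented by a locally integrable $H(F)$-invariant function. By hypothesis, the function representing $\Theta$ vanishes on the elliptic set. Integrating first along the orbits and using \eqref{equ cuspidal}, we get $z(\pi)\Theta(f)=\Theta(zf)=0$.
\end{proof}

\section{Relative trace formulae}\label{sec rtf}

We return to the number fields of the introduction. Let $S$ be a finite set of places that contains the archimedean ones and a finite place $v_0$. We assume that outside $S$ the field $F_v$ is good, $\kappa$ is a unit, and $\psi_v$ and $\Pi_v$ are unramified. In this section, adelic measures are products of local ones, and the groups of integral points have volume one outside $S$.

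For a Schwartz function $f$ on $X(\BA)$, set
$$\theta_f(g)=\sum_{x\in X(F)}f(x\cdot g),\qquad g\in[G].$$
This function has uniform moderate growth. We define $\theta_{f'}$ on $[G']$ and $\theta_{f^\fe}$ on $[G_\fe]$ in the same way, where $G_\fe=\R_{E/F}H_\fe$. Let $\mathcal{E}$ be the finite set of global data $\fe$ with $\eta_d$ unramified outside $S$ and $(n_2,d)\neq(1,1)$.

\subsection{The geometric side}
Consider functions $f$, $f'$ and $f^\fe$, for $\fe\in\mathcal{E}$, which match at every finite place and over $F_\infty$. We allow Schwartz functions at infinity. Outside $S$ they are the basic functions, except at finitely many split places, where they are corresponding spherical functions.

\begin{prop}\label{prop geom}
Assume that $f_{v_0}$ is elliptic, and that $f'_{v_0}$ and the $f^\fe_{v_0}$ are elliptic and balanced. Then
$$\int_{[H]}\theta_f=\int_{[H']}\theta_{f'}+\sum_{\fe\in\mathcal{E}}c_\fe\int_{[H_\fe]}\theta_{f^\fe},$$
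where the $c_\fe$ are constants independent of the functions.
\end{prop}

\begin{proof}
Only points with elliptic invariant contribute. Embed each space equivariantly as a closed subvariety of a representation of the acting group. An elliptic point has a closed orbit and an anisotropic stabilizer, so it has no limit under a non-trivial $F$-cocharacter. On a Siegel set, it therefore has a non-zero coordinate that is stretched by a fixed positive power of the height. Hence the sums of absolute values decrease rapidly, and all three integrals unfold to absolutely convergent sums of orbital integrals.

Fix an elliptic $p$, and write $K=\prod_{i=1}^jK_{(i)}$ as a product of fields. Give $[T_p]$ its Tamagawa volume $2^j$. By class field theory the sequence
$$1\longrightarrow A_p\longrightarrow\bigoplus_vA_{p,v}\longrightarrow\{\pm1\}^j\longrightarrow1$$
is exact, the last map being given by the quadratic characters $\eta_{(i)}$ of the factors. By Lemma \ref{lem orbits} and Fourier inversion, the contribution of $p$ to $\int_{[H]}\theta_f$ is
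\begin{equation}\label{equ prestab}
\sum_{J\subset\{1,\dots,j\}}\ \prod_v\ \sum_{a\in A_{p,v}}\eta_{J,v}(a)\Orb(x_a,f_v),\qquad\eta_J=\prod_{i\in J}\eta_{(i)}.
\end{equation}

The same formula holds for $f'$, with $y_a$ in place of $x_a$. For $f'$ the terms with $J\neq\emptyset$ vanish: $p$ is elliptic at $v_0$, so $\eta_{J,v_0}$ is non-trivial, and $f'_{v_0}$ is balanced. Thus the terms $J=\emptyset$ of \eqref{equ prestab} add up to $\int_{[H']}\theta_{f'}$.

A non-empty $J$ gives a factorization $p=p_1p_2$, where $p_2$ collects the factors in $J$. It thereby gives a datum $\fe$. The pair $(p_1,p_2)$ is the invariant of exactly two geometric orbits in $X_\fe$, and both contain a rational point $x_\fe$ because $H_\fe$ is quasi-split. By the product formula we may replace $\eta_{J,v}$ by $\Delta_v(x_\fe,\cdot)$ in \eqref{equ prestab}. The term vanishes unless $\fe\in\mathcal{E}$, by Lemma \ref{lem balanced}(2). For $\fe\in\mathcal{E}$ it equals $\prod_v\SOrb(x_\fe,f_v^\fe)$.

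Finally, Proposition \ref{prop mobius} identifies a geometric orbit in $X_\fe$ with a strongly regular conjugacy class of $H_\fe$. So the usual pre-stabilization \cite{kot} applies. The contribution of this orbit to $\int_{[H_\fe]}\theta_{f^\fe}$ is the Tamagawa number of $H_\fe$ times a sum of adelic orbital integrals, twisted by characters. Since $T_p$ is anisotropic at $v_0$, a non-trivial character stays non-trivial there, and its term vanishes because $f^\fe_{v_0}$ is balanced. What remains is $\prod_v\SOrb(x_\fe,f^\fe_v)$. Summing over $p$ gives the result.
\end{proof}

\subsection{The spectral side}
Let $\theta_{f,\pi}$ and $\theta_{f',\Pi}$ be the projections of $\theta_f$ and $\theta_{f'}$ to $\pi\in\Pk(\Pi)$ and to $\Pi$. Put
$$J_\pi(f)=\int_{[H]}\theta_{f,\pi},\qquad I_\Pi(f')=\int_{[H']}\theta_{f',\Pi}.$$
Since $X(F)$ is a single $G(F)$-orbit, unfolding $\pair{\theta_f,\varphi}$ shows that $J_\pi$ is the adelic relative character $\Theta_{\pi,\CP,\CP}$.

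\begin{thm}\label{thm comparison}
Let $f=\otimes f_v$ and $f'=\otimes f'_v$ be matching compactly supported functions, basic outside $S$. Assume that $f_{v_0}$ is elliptic and that $f'_{v_0}$ is elliptic and balanced. Then
$$\sum_{\pi\in\Pk(\Pi)}J_\pi(f)=I_\Pi(f').$$
\end{thm}

\begin{proof}
Choose the $f^\fe$ by (T1), Theorem \ref{thm transfer} and Lemma \ref{lem balanced}.

\emph{Step 1: multipliers.} Consider the Weyl-invariant entire functions of the infinitesimal character of $G'(F_\infty)$ which decrease rapidly in vertical strips. Let $\mathcal{M}$ be the tensor product of this algebra with the spherical Hecke algebra of $G'$ at the split places outside $S$. An element $\mu\in\mathcal{M}$ takes a value $\mu(\Pi')$ on each isobaric representation $\Pi'$ of $G'(\BA)$ that is unramified outside $S$.

By \cite[Sect.~2]{blzz}, $\mu$ acts as a multiplier on the Schwartz functions on $G'(\BA)$ of a given level that are finite under a maximal compact subgroup at infinity. Through the $L$-embeddings it acts similarly for $G$ and $G_\fe$. Each of our test functions is a finite sum of smoothings by such functions. We thus obtain Schwartz functions $\mu f$, $\mu f'$ and $\mu f^\fe$, unchanged at the finite places of $S$.

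These are finite sums of matching families. Indeed, $\mu$ involves only split places, where the spaces are the groups $H$, $H_\fe$ and twisted $\PGL_N$, and where $\mu$ acts by its restriction to the diagonal. At finite places we apply (T2). At infinity we apply (T3) to Paley--Wiener functions approximating $\mu$, and use the continuity of orbital integrals on the Schwartz space. So Proposition \ref{prop geom} applies to $\mu f,\mu f',\mu f^\fe$.

\emph{Step 2: choice of $\mu$.} By \cite{art}, each representation in the spectral decomposition of $L^2([G])$ or $L^2([G_\fe])$ transfers to an isobaric representation of $G'(\BA)$, compatibly with infinitesimal characters. The transfer is not cuspidal for $G_\fe$, nor for the continuous spectrum of $G$. We only need the representations with vectors of the level of our test functions. At a finite place of $S$ they lie in finitely many Bernstein components. The cuspidal support of the transfer is determined by that of the representation \cite{moe}. So there is a compact open subgroup $C$ of the finite adelic points of $G'$, hyperspecial outside $S$, which fixes $f'$ and a non-zero vector in the representation induced from the cuspidal support of each transfer.

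By Ramakrishnan \cite{ram}, an isobaric representation of $G'(\BA)$ is determined by its components at almost all split places. We may therefore apply the isolation theorem of \cite[Theorem 1.1 and Sect.~3]{blzz}, with Hecke operators at the split places only. It gives a multiplier with value $1$ at $\Pi$ and value $0$ at every other cuspidal datum of level $C$, including all unramified twists. After multiplication by a Gaussian it is an element $\mu\in\mathcal{M}$.

\emph{Step 3: conclusion.} On vectors of the given level, $\mu$ acts on $L^2([G'])$ as the projection to $\Pi$. It acts on $L^2([G])$ as the projection to the sum of the members of $\Pk(\Pi)$, and on $L^2([G_\fe])$ as zero. The same is true on functions of uniform moderate growth, as one sees by pairing with compactly supported functions. Hence
$$\theta_{\mu f}=\sum_{\pi\in\Pk(\Pi)}\theta_{f,\pi},\qquad\theta_{\mu f'}=\theta_{f',\Pi},\qquad\theta_{\mu f^\fe}=0.$$
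The theorem follows from Proposition \ref{prop geom}.
\end{proof}

\subsection{Periods on the linear group}
If $\Pi$ descends to $\sigma$, put
$$\CL^S=\frac{L^S(1,\sigma,\wedge^2\otimes\eta)}{L^S(1,\sigma,\wedge^2)}.$$

\begin{prop}\label{prop linear}
The representation $\Pi$ descends if and only if $L^S(s,\Pi,\As)$ has a pole at $s=1$. If it does not descend, then $I_\Pi=0$. If it descends to $\sigma$, then $0<\CL^S<\infty$, and for $f'$ basic outside $S$,
$$I_\Pi(f')=\CL^S\prod_{v\in S}I_{\sigma_v}(f'_v).$$
\end{prop}

\begin{proof}
By \cite{fli88}, the integral over $[H']$ is non-zero on $\Pi$ if and only if the Asai $L$-function has a pole. So $I_\Pi=0$ if there is no pole. A pole forces $\Pi$ to be conjugate self-dual, hence Galois invariant. By \cite{ac} we then have $\Pi=\bc(\sigma)$. As $N$ is odd, there is a unique such $\sigma$ with trivial central character. For any such $\sigma$,
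\begin{equation}\label{equ asai}
L^S(s,\Pi,\As)=L^S(s,\sigma,\mathrm{Sym}^2)L^S(s,\sigma,\wedge^2\otimes\eta).
\end{equation}
The twisted exterior square $L$-functions are finite at $s=1$ because $N$ is odd \cite{js90}, and non-zero there \cite{sha}. So \eqref{equ asai} has a pole exactly when $L^S(s,\sigma\times\sigma)$ has one, that is, when $\sigma$ is self-dual. In that case the Euler products are positive for real $s>1$, so $\CL^S>0$.

Now let $\sigma$ be self-dual, and write $W_\varphi$ for the Whittaker function of $\varphi$. Unfolding the same mirabolic Eisenstein series twice \cite{js81,fli88} gives, with one constant $C_0$,
\begin{align*}
\pair{\varphi,\varphi}&=C_0\operatorname*{Res}_{s=1}L^S(s,\sigma\times\sigma)\int_{U(F_S)\backslash Q(F_S)}|W_\varphi(q)|^2\,dq,&&\varphi\in\sigma,\\
\int_{[H']}\varphi&=C_0\operatorname*{Res}_{s=1}L^S(s,\Pi,\As)\int_{U(F_S)\backslash Q(F_S)}W_\varphi(\varepsilon_\tau q)\,dq,&&\varphi\in\Pi,
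\end{align*}
for $\varphi$ spherical outside $S$.

Jacquet's global Bessel identity (\cite{jac05}, \cite[Sect.~10]{flo}), integrated over the center, says the following. The Whittaker coefficient of $\theta_{f',\Pi}$ equals the global Bessel distribution of $\sigma$, evaluated at a Kloosterman transfer of $f'$. By the first formula above, the Whittaker function of $\theta_{f',\Pi}$ on $G'(F_S)$ is therefore
$$\Big(C_0\operatorname*{Res}_{s=1}L^S(s,\sigma\times\sigma)\Big)^{-1}\prod_{v\in S}\CW_{\sigma_v}(f'_v).$$
Insert this into the second formula. The ratio of the two residues is $\CL^S$ by \eqref{equ asai}. The factors $|2|_v^k|\kappa|_v^l$ in \eqref{equ I} have product $1$ over $S$.
\end{proof}

\section{Factorization of Galois periods}\label{sec periods}

\subsection{The global relative character}

\begin{prop}\label{prop global}
Suppose that $\Pi$ descends to $\sigma$, that $\Pi$ is regular at $v_0$, and that $\sigma_{v_0}$ is transferable. Then every $\sigma_v$ is transferable, and for all $f=\otimes f_v$ basic outside $S$,
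\begin{equation}\label{equ global}
\sum_{\pi\in\Pk(\Pi)}J_\pi(f)=\CL^S\prod_{v\in S}\Theta_{\sigma_v}(f_v).
\end{equation}
\end{prop}

\begin{proof}
Each $I_{\sigma_v}$ is non-zero, and each $f'_v$ has a match. So we can choose matching pairs with $I_{\sigma_v}(f'_v)\neq0$ for all $v\in S$. By Proposition \ref{prop elliptic} we can take $f_{v_0}$ elliptic. Since $\sigma_{v_0}$ is transferable, we may then take $f'_{v_0}$ elliptic and balanced.

Theorem \ref{thm comparison} and Proposition \ref{prop linear} give
$$\sum_\pi J_\pi(f)=\CL^S\prod_{v\in S}I_{\sigma_v}(f'_v).$$
Let the pair vary at one place $v\neq v_0$. As a function of $f_v$, the left side is a finite sum of relative characters of members of $\Pk(\Pi_v)$. So $\sigma_v$ is transferable. As $S$ is arbitrary, this holds for every $v$.

It follows that \eqref{equ global} holds whenever $f_{v_0}$ is elliptic. Both sides are sums of relative characters in the variable $f_{v_0}$. By Proposition \ref{prop elliptic}, they agree for all $f_{v_0}$.
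\end{proof}

\subsection{Unramified representations}
Under (R2), the hypothesis on $\sigma_{v_0}$ holds by \eqref{equ split}. We deduce from this that it also holds under (R1), by a globalization argument of the usual kind.

\begin{prop}\label{prop unram}
Suppose that $\Pi$ descends to $\sigma$ and satisfies \textup{(R1)} at $v_0$. Then $\sigma_{v_0}$ is transferable.
\end{prop}

\begin{proof}
Let $q$ be the size of the residue field at $v_0$, and put
$$\Omega=\{t\in(\BC^\times)^n\mid q^{-1/2}<|t_i|<q^{1/2}\}.$$
For $t\in\Omega$, let $\sigma_t$ be the unramified principal series of $H'(F_{v_0})$ with eigenvalues $t_i^{\pm1},1$. Both $\sigma_t$ and its base change are irreducible and generic. We have $\sigma_{v_0}=\sigma_{t_0}$ for some $t_0\in\Omega$.

The definitions of Sect.~\ref{subsec gl} make sense for all $t\in\Omega$. The Jacquet integrals are holomorphic in $t$. The integrals over $U\backslash Q$ converge locally uniformly on $\Omega$, and the pairing used in $B_{\sigma_t}$ is non-degenerate. Hence $t\mapsto I_{\sigma_t}(f')$ is holomorphic for each $f'$.

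Choose a quadratic extension $\dot E/\dot F$ of totally real fields which has $E_{v_0}/F_{v_0}$ as a completion. Choose also a finite split place $v_1$. By \cite{shin}, there are cuspidal representations of $\Sp_{2n}$ over $\dot F$ which are Steinberg at $v_1$ and unramified at $v_0$, and whose Satake parameters at $v_0$ fill a dense subset $\Sigma$ of the compact torus $|t_i|=1$.

Because of the Steinberg component, their transfers $\dot\sigma$ to $\PGL_N$ are cuspidal and Steinberg at $v_1$; see \cite[Sect.~2]{ks}. Since $N$ is odd, $\bc(\dot\sigma)$ is cuspidal as well, and it satisfies (R2) at $v_1$. Proposition \ref{prop global} now shows that $\sigma_t$ is transferable for $t\in\Sigma$.

Let $z$ lie in the Bernstein center of $G(F_{v_0})$, and let $z(t^2)$ be its value on the unramified principal series with parameter $(t_i^2)$. For $t\in\Sigma$ we conclude:
\begin{itemize}
\item if $f'$ matches $0$, then $I_{\sigma_t}(f')=0$;
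\item if $f'$ matches $f$ and $f''$ matches $zf$, then $I_{\sigma_t}(f'')=z(t^2)I_{\sigma_t}(f')$.
\end{itemize}
A holomorphic function on $\Omega$ that vanishes on $\Sigma$ is zero. So both statements hold at $t_0$.

By Theorem \ref{thm transfer}, the rule $\Theta(f)=I_{\sigma_{t_0}}(f')$ defines an $H(F_{v_0})$-invariant distribution on $X(F_{v_0})$. It factors through the quotient of $C_c^\infty(X(F_{v_0}))$ by the maximal ideal $\mathfrak{m}$ of the Bernstein center at $t_0^2$.

Let $\mathsf{W}$ be the Weyl group. The parameter $t_0^2$ has trivial stabilizer, so the Iwahori--Hecke algebra modulo $\mathfrak{m}$ has dimension $|\mathsf{W}|^2$. The unique member $\pi$ of $\Pk(\Pi_{v_0})$ gives a simple module of dimension $|\mathsf{W}|$. So this algebra is a matrix algebra, and the quotient above is a direct sum of copies of $\pi$. Their number is finite by \cite{del}. Hence $\Theta$ is a finite sum of relative characters of $\pi$.
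\end{proof}

\subsection{Local periods}
From now on $\Pi$ is regular at $v_0$. If $\Pi$ descends to $\sigma$, then \eqref{equ global} holds by Propositions \ref{prop global} and \ref{prop unram}. By linear independence, $\Theta_{\sigma_v}$ determines a sesquilinear form $B_{\pi_v}$ on each $\pi_v\in\Pk(\Pi_v)$. This form depends only on $\sigma_v$ and $\pi_v$.

Let $\pi\in\Pk(\Pi)$ be spherical outside $S$, and let $\varphi^S$ be a spherical unit vector. Comparing the $\pi$-components of \eqref{equ global}, we get
\begin{equation}\label{equ forms}
\overline{\CP(\varphi_1\otimes\varphi^S)}\,\CP(\varphi_2\otimes\varphi^S)=\CL^S\Big(\bigotimes_{v\in S}B_{\pi_v}\Big)(\varphi_1,\varphi_2),\qquad\varphi_1,\varphi_2\in\pi_S.
\end{equation}
Here the measures are those of Sect.~\ref{sec rtf}.

\begin{thm}\label{thm local}
Suppose that $\Pi$ descends to $\sigma$. For each $v$ there are $\zeta_v\in\BC$ of modulus one and $\alpha_{\pi_v}\in\Hom_{H(F_v)}(\pi_v,\BC)$ such that
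$$B_{\pi_v}=\zeta_v\,\bar\alpha_{\pi_v}\otimes\alpha_{\pi_v}\qquad\textrm{for all }\pi_v\in\Pk(\Pi_v).$$
These forms have the properties stated in Theorem \ref{intro local}.
\end{thm}

\begin{proof}
We may assume that $v\in S$. For each other $u\in S$ we have $\Theta_{\sigma_u}\neq0$. So we can choose $\pi_u\in\Pk(\Pi_u)$ and $\varphi_u\in\pi_u$ with $B_{\pi_u}(\varphi_u,\varphi_u)\neq0$.

For every $\pi_v\in\Pk(\Pi_v)$, the product of $\pi_v$, these $\pi_u$ and the spherical members outside $S$ is automorphic. Apply \eqref{equ forms} to it, with the vectors $\varphi_u$ fixed. We find $B_{\pi_v}=c\,\bar\ell\otimes\ell$, where
$$\ell(\varphi_v)=\CP\big(\varphi_v\otimes(\otimes_u\varphi_u)\otimes\varphi^S\big)$$
and $c\neq0$ does not depend on $\pi_v$. The form $\ell$ is $H(F_v)$-invariant. Take $\zeta_v=c/|c|$ and $\alpha_{\pi_v}=|c|^{1/2}\ell$.

The character identity is now the definition of $\Theta_{\sigma_v}$. Uniqueness follows from linear independence. Some $\alpha_{\pi_v}$ is non-zero because $I_{\sigma_v}\neq0$. The description at split places is \eqref{equ split}.
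\end{proof}

\subsection{The period formula}

\begin{thm}\label{thm main}
Let $\pi\in\Pk(\Pi)$. If $\CP$ is non-zero on $\pi$, then $\Pi$ descends. If $\Pi$ descends, then the formula of Theorem \ref{intro main} holds for every $S$ as in Sect.~\ref{sec rtf} outside which $\varphi$ is spherical.
\end{thm}

\begin{proof}
Suppose that $\CP$ is non-zero on $\pi$. By linear independence, $\sum_{\pi'}J_{\pi'}(f)\neq0$ for some $f=\otimes f_v$ which is basic outside a large $S$. By Proposition \ref{prop elliptic} we may take $f_{v_0}$ elliptic. Choose $f'$ by Theorem \ref{thm transfer} and Lemma \ref{lem balanced}. Then $I_\Pi(f')\neq0$ by Theorem \ref{thm comparison}, so $\Pi$ descends by Proposition \ref{prop linear}.

Now suppose that $\Pi$ descends. Taking absolute values in \eqref{equ forms} and using Theorem \ref{thm local}, we get
$$\frac{|\CP(\varphi)|^2}{\pair{\varphi,\varphi}}=\CL^S\prod_{v\in S}\frac{|\alpha_{\pi_v}(\varphi_v)|^2}{\pair{\varphi_v,\varphi_v}}$$
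for the measures of Sect.~\ref{sec rtf}. The Tamagawa measures on $H(\BA)$ and $G(\BA)$ are obtained from these on dividing by $\prod_{i=1}^n\zeta_F^S(2i)$ and by $\prod_{i=1}^n\zeta_F^S(2i)L^S(2i,\eta)$ respectively. This multiplies the left side by $\prod_{i=1}^nL^S(2i,\eta)/\zeta_F^S(2i)$.
\end{proof}

\begin{cor}\label{cor nonzero}
The assertions of Corollary \ref{intro nonzero} hold. Moreover, if $\Pi$ descends, then $\alpha_{\pi_v}\neq0$ in each of the following cases:
\begin{itemize}
\item $v$ splits and $\pi_v$ has the form $\rho^\vee\otimes\rho$;
\item $\Pk(\Pi_v)$ has a single member;
\item $v$ lies outside a set $S$ as in Sect.~\ref{sec rtf}, and $\pi_v$ is spherical.
\end{itemize}
\end{cor}

\begin{proof}
The first two cases follow from Theorem \ref{thm local}. Suppose that $\Pi$ descends. For each $v\in S$ choose a member with $\alpha_{\pi_v}\neq0$, and take the spherical members outside $S$. By Theorem \ref{thm main} and $\CL^S\neq0$, this product has non-zero period on a vector that is spherical outside $S$. Applying the formula with $S\cup\{v\}$ in place of $S$ gives the third case. The criterion for a given $\pi$ follows from Theorem \ref{thm main} and Proposition \ref{prop linear}.
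\end{proof}

\end{document}
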